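\documentclass[a4paper,11pt]{article}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problem*}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\T}{\mathcal{T}}

\title{Lattices in $\tilde{A}_2$-buildings with a prescribed\\
translation plane at every vertex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Pi$ be the translation plane of a spread of $\PG(3,q)$ that is invariant
under a symplectic polarity. With finitely many possible exceptions, we show that
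$\Pi$ is the residue at every vertex of an $\tilde{A}_2$-building with a cocompact
lattice. This covers the Hall planes, the subregular planes, the planes of flocks
of quadratic cones and the L\"uneburg planes, and solves a problem of Kantor from
1986 for infinitely many non-Desarguesian planes in each characteristic. For large
$q$, each single plane $\Pi$ occurs in at least $\exp(cq^5\log q)$ such buildings.
\end{abstract}

\tableofcontents

\section{Introduction}

The link of a vertex in a thick $\tilde{A}_2$-building is the incidence graph of a
projective plane, called the \textbf{residue plane} at that vertex. In buildings
that come from algebraic groups, these planes are Desarguesian. Ronan \cite{Ronan}
showed that any plane can occur in some building, but his construction gives no
control over automorphisms. Kantor \cite[p.~124]{Kantor} asked for a building with
finite non-Desarguesian residue planes and a \textbf{cocompact lattice}, that is, a
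group of automorphisms with finite vertex stabilizers and finitely many orbits.

Radu \cite{Radu} found an example by a computer search. Its residue planes are
Hughes planes of order~$9$. To our knowledge, this is the only non-Desarguesian
plane for which such a building appears in the literature. The infinite families of
$\tilde{A}_2$-lattices in \cite{CMSZ,Essert,Witzel,BCL,Loue} all have Desarguesian
residue planes. This leaves open the general form of Kantor's problem.

\begin{problem*}
Which finite projective planes are the residue plane at every vertex of an
$\tilde{A}_2$-building with a cocompact lattice?
\end{problem*}

Most known finite planes are translation planes or their duals. Those of dimension
two over their kernel come from \textbf{spreads} of $\PG(3,q)$, i.e.\ from
partitions of the point set into lines. We call a spread \textbf{self-polar} if
some symplectic polarity of $\PG(3,q)$ permutes its lines. This condition does not
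ask the plane to be self-dual, nor does it prescribe any collineation beyond those
that all such planes have.

\begin{theorem}\label{main}
There are constants $q_0$ and $c>0$ with the following property. Let $\Pi$ be the
translation plane, of order $q^2$, of a self-polar spread of $\PG(3,q)$. Suppose
that $q\geq q_0$, or that $q$ is odd and $q\geq 7$. Then there are an
$\tilde{A}_2$-building $\Delta$ and a group $\Gamma\leq\Aut(\Delta)$ such that:
\begin{enumerate}[(1)]
\item The residue plane at every vertex of $\Delta$ is isomorphic to $\Pi$.
\item The group $\Gamma$ preserves types and is transitive on the vertices of each
type, with cyclic vertex stabilizers of order $q-1$. In particular, it is a
cocompact lattice.
\end{enumerate}
If $q\geq q_0$, then moreover:
\begin{enumerate}
\item[(3)] There are at least $\exp(c\,q^5\log q)$ pairwise non-isomorphic
buildings $\Delta$ for which such a group $\Gamma$ exists.
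\end{enumerate}
\end{theorem}

\begin{corollary}\label{families}
For $q$ as in Theorem~\ref{main}, its conclusions hold for the following planes of
order $q^2$:
\begin{enumerate}[(i)]
\item the Hall plane and, more generally, every subregular plane;
\item the plane of every flock of a quadratic cone in $\PG(3,q)$;
\item the plane of every symplectic spread of $\PG(3,q)$, such as a L\"uneburg plane;
\item when $q=r^2$, the Hiramine--Matsumoto--Oyama lifts of an arbitrary spread of
$\PG(3,r)$.
\end{enumerate}
\end{corollary}

The buildings in (3) are also pairwise non-quasi-isometric, by \cite{KW}. The
groups $\Gamma$ have Property~(T) \cite[Theorem~5.7.7]{BHV}, and their non-trivial
normal subgroups have finite index \cite{BFL,LW}. When $\Pi$ is not Desarguesian,
all their finite-dimensional linear representations over fields have finite image
\cite{BCL}.

The proof does not use a computer. Its starting point is Radu's observation that a
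correlation of a plane nearly produces a lattice, and fails only because of its
absolute points \cite[\S3.3]{Radu}. Our planes usually have no correlation.
However, after dividing by a group of homologies they look like $\PG(3,q)$, which
has a polarity for which \emph{every} point is absolute. The problem then splits
into independent problems on the isotropic lines, and Latin squares solve each of
them.

We do not solve the problem above in full, even for all spreads of $\PG(3,q)$. The
limits of the method are discussed in \S\ref{limits}.

\section{Previous work on the subject}

\subsection{Triangle presentations and complexes of groups}

Cartwright, Mantero, Steger and Zappa \cite{CMSZ} encode a group acting simply
transitively, by type-rotating automorphisms, on the vertices of an
$\tilde{A}_2$-building by a \emph{triangle presentation}. This is a set of triples
of points of the residue plane, which describes the triangles of the quotient.
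Radu's example is of this kind. Essert \cite{Essert} instead uses a complex of
groups whose vertex groups are Singer groups. In \S\ref{mod} we combine these two
standard devices, using the following result.

\begin{theorem}\label{develop}
Consider a complex of groups over a finite connected complex of Euclidean
equilateral triangles whose vertices are properly coloured by $0,1,2$. Suppose
that, in the local development at each vertex, the link is the incidence graph of a
projective plane. Then the complex of groups is developable, and its universal
development is an $\tilde{A}_2$-building with these links.
\end{theorem}

\begin{proof}
The links have girth $6$ and edges of length $\pi/3$, so the complex of groups is
non-positively curved. By \cite[Theorem~III.$\mathcal{C}$.4.17]{BH} it is
developable, and its universal development is CAT(0), hence simplicial. A simply
connected complex with such links is a building by \cite{Tits}.
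\end{proof}

\subsection{Triangle decompositions}

A \textbf{triangle decomposition} of a graph is a partition of its edges into
triangles. Those of $K_{n,n,n}$ are the Latin squares of order $n$. A tripartite
graph is \textbf{divisible} if each vertex has equally many neighbours in the two
parts that do not contain it.

The next statement is a case of \cite[Theorem~1.2]{BKLOT}, which builds on
\cite{BD}.

\begin{theorem}[Barber--K\"uhn--Lo--Osthus--Taylor]\label{dense}
For all sufficiently large $n$, a divisible tripartite graph with parts of size $n$,
in which each vertex has at least $0.97n$ neighbours in each of the other parts,
has a triangle decomposition.
\end{theorem}

For small odd $q$ we use the existence of Latin squares with disjoint subsquares of
at most two orders \cite{DP,Heinrich,KSD}, in the following special case.

\begin{theorem}\label{holey}
Let a set $L$ of even size at least $8$ be partitioned into classes of size $1$ or
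$2$. Take three copies of $L$, and join two elements of different copies when they
lie in different classes. The resulting graph has a triangle decomposition.
\end{theorem}

\section{The strategy}

From now on, the index $i$ is taken modulo $3$.

\subsection{Triangle presentations modulo a group}\label{mod}

Let $C$ be a finite abelian group acting by collineations on a finite projective
plane. We call the action \textbf{plain} if each point and each line is either
fixed or has trivial stabilizer, and if the flags joining a given orbit of points
to a given orbit of lines form at most one orbit. Two orbits joined by a flag are
\textbf{incident}. An orbit is \textbf{fixed} if it consists of a fixed element.

\begin{definition}\label{def}
Let $C$ act plainly on planes $\Pi_0,\Pi_1,\Pi_2$, and let $P_i$ and $L_i$ be the
sets of orbits of points and of lines of $\Pi_i$. A \textbf{triangle presentation
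modulo $C$} consists of bijections $\lambda_i\colon P_i\to L_{i+1}$ matching fixed
orbits with fixed orbits, and a set $\T\subseteq P_0\times P_1\times P_2$, such
that:
\begin{enumerate}[(1)]
\item for each $i$, the map
$(x_0,x_1,x_2)\mapsto(\lambda_{i-1}(x_{i-1}),x_i)$ is a bijection from $\T$ onto
the set of incident pairs in $L_i\times P_i$;
\item no triple in $\T$ has exactly two fixed entries.
\end{enumerate}
The pair in (1) is the \textbf{corner} of the triple in $\Pi_i$.
\end{definition}

\begin{proposition}\label{building}
Suppose that a triangle presentation modulo $C$ contains a triple with a non-fixed
entry. Then there are an $\tilde{A}_2$-building $\Delta_\T$, with residue plane
$\Pi_i$ at each vertex of type $i$, and a type-preserving group
$\Gamma_\T\leq\Aut(\Delta_\T)$ that is transitive on the vertices of each type,
with vertex stabilizers isomorphic to $C$.
\end{proposition}

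\begin{proof}
Let $Y$ be the complex with vertices $v_0,v_1,v_2$, with an edge from $v_i$ to
$v_{i+1}$ for each element of $P_i$, and with a triangle on the edges $x_0,x_1,x_2$
for each triple of $\T$. Attach a group $G_\sigma\leq C$ to each cell $\sigma$. It
is $C$ for the vertices, for the fixed edges and for the triangles with three fixed
edges. It is trivial for all other cells. The maps between these groups are the
inclusions.

Fix $i$. By Definition~\ref{def}(1), the edges at $v_i$ correspond bijectively to
the orbits of points and lines of $\Pi_i$, and the triangles correspond bijectively
to the orbits of flags. For each such cell $\sigma$, choose an element $\xi_\sigma$
of the corresponding orbit. Its stabilizer is $G_\sigma$; for triangles this
follows from Definition~\ref{def}(2). Given a triangle $\tau$ and one of its edges
$e$ at $v_i$, choose $g_{e,\tau}\in C$ such that $g_{e,\tau}^{-1}\xi_e$ belongs to
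the flag $\xi_\tau$. Take these elements as the twisting elements at $v_i$. The
axioms of a complex of groups hold because $C$ is abelian and $Y$ has
dimension~$2$.

By definition \cite[III.$\mathcal{C}$.4.20]{BH}, the subdivided link in the local
development at $v_i$ has vertices $(gG_\sigma,\sigma)$, and $(gG_\tau,\tau)$ is
joined to $(gg_{e,\tau}^{-1}G_e,e)$. The map $(gG_\sigma,\sigma)\mapsto g\xi_\sigma$
therefore identifies it with the subdivided incidence graph of $\Pi_i$.
Theorem~\ref{develop} now gives $\Delta_\T$. The fundamental group $\Gamma_\T$ of
the complex of groups acts on it with quotient $Y$ and stabilizers $G_\sigma$. The
action is faithful because some triangle has trivial stabilizer.
\end{proof}

\subsection{The quotient of a translation plane}

Let $V=\F_q^4$ with $q>2$, and let $P$ be the point set of the projective space
$\PG(3,q)$ of $V$. We identify subspaces of $V$ with their sets of points. Fix a
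non-degenerate alternating form on $V$, and write $\perp$ for orthogonality. Each
plane of $\PG(3,q)$ equals $u^\perp$ for a unique $u\in P$. A line $L$ is
\textbf{isotropic} if $L^\perp=L$. There are $(q+1)(q^2+1)$ isotropic lines, and
two distinct orthogonal points lie on exactly one of them.

Let $\Sigma$ be a spread, and let $W(y)$ be its line through the point $y$. It has
$q^2+1$ lines, and each plane contains exactly one of them. The set
$\Sigma^\perp=\{W^\perp\mid W\in\Sigma\}$ is again a spread.

The points of the translation plane $\Pi(\Sigma)$ are the vectors of $V$ and symbols
$\infty_W$ for $W\in\Sigma$. Its lines are the sets $(v+W)\cup\{\infty_W\}$, which
we write as $v+W$, and the line $\ell_\infty$ formed by all the $\infty_W$. The
group $C=\F_q^*$ acts on $\Pi(\Sigma)$ by scalar multiplication.

\begin{lemma}\label{quotient}
This action is plain. The fixed points are $0$ and the $\infty_W$, and the other
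point orbits are the points $y\in P$. The fixed lines are $\ell_\infty$ and the
$W\in\Sigma$, and the other line orbits are the planes $u^\perp$. The incident pairs
are:
\begin{enumerate}[(A)]
\item $(u^\perp,y)$, where $u\perp y$ and $u\notin W(y)^\perp$;
\item $(W,y)$, where $y\in W$;
\item $(u^\perp,\infty_W)$, where $u\in W^\perp$;
\item $(\ell_\infty,\infty_W)$, $(W,\infty_W)$ and $(W,0)$, where $W\in\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group acts freely on the non-zero vectors and on the cosets $v+W$ with
$v\notin W$. The orbit of such a coset is determined by the plane
$\langle v,W\rangle$, and every plane arises from exactly one orbit.

The orbit of a flag $(v+W,v)$ with $v\notin W$ is determined by $y=\langle v\rangle$
and $u^\perp=\langle v,W\rangle$. The pairs that arise are those for which
$y\in u^\perp$ and the spread line in $u^\perp$ is not $W(y)$. This gives (A). The
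remaining flags contain a fixed element, and give (B), (C) and (D).
\end{proof}

The spread enters (A) only by deleting some pairs from the orthogonality relation.
On each isotropic line, these deletions are evenly distributed.

\begin{lemma}\label{holes}
Let $L\notin\Sigma$ be an isotropic line. For $y\in L$, the lines $L$ and
$W(y)^\perp$ meet in exactly one point $h(y)$. The map $h$ is a permutation of $L$,
and it fixes $y$ if and only if $W(y)$ is isotropic.
\end{lemma}

\begin{proof}
Both lines lie in the plane $y^\perp$. They are distinct, since otherwise
$W(y)=L^\perp=L$. If $h(y)=h(y')$, then $W(y)=W(y')$ because $\Sigma^\perp$ is a
spread, and so $y=y'$ because $L\notin\Sigma$. Finally, $h(y)=y$ means that $y$ is
orthogonal to all of the line $W(y)$ through it, i.e.\ that $W(y)$ is isotropic.
\end{proof}

\subsection{Reduction to the isotropic lines}

A pair of kind (B) or (C) has to be a corner of a triple whose third corner is of
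kind (A). The permutations in the next definition choose these third corners so
that what remains on each isotropic line is divisible.

\begin{definition}\label{admissible}
Let $\Sigma_0,\Sigma_1,\Sigma_2$ be spreads that contain the same isotropic lines,
and write $W_i(y)$ for the line of $\Sigma_i$ through $y$. Permutations
$\mu_0,\mu_1,\mu_2$ of $P$ are \textbf{admissible} if, for each $i$:
\begin{enumerate}[(a)]
\item $x\perp\mu_i(x)$ and $x\notin W_i(\mu_i(x))^\perp$ for all $x\in P$;
\item $\mu_i$ maps the lines of $\Sigma_{i-1}$ onto the lines of
$\Sigma_{i+1}^\perp$;
\item for each isotropic line $L$, the set
$S_L=\{x\in L\mid\mu_i(x)\in L\setminus\{x\}\}$ is invariant under $\mu_i$ and does
not depend on $i$.
\end{enumerate}
\end{definition}

Fix admissible permutations. Let $\mathcal{L}$ be the set of isotropic lines that
are not in the spreads. For $L\in\mathcal{L}$, let $h_i$ be the permutation of $L$
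given by Lemma~\ref{holes} for $\Sigma_i$. Define a tripartite graph $G_L$ on three
copies of $L$ by joining $u$ in copy $i-1$ to $y$ in copy $i$ when
\[
u\neq y,\qquad u\neq h_i(y),\qquad y\neq\mu_i(u).
\]

\begin{lemma}\label{divisible}
The graph $G_L$ is divisible, and each vertex has at least $q-2$ neighbours in each
of the other parts.
\end{lemma}

\begin{proof}
For $x\in L$, put $a(x)=0$ if $W_i(x)$ is isotropic and $a(x)=1$ otherwise. Put
$b(x)=1$ if $x\in S_L$ and $b(x)=0$ otherwise. Neither number depends on $i$.

Consider the ordered pairs of distinct points of $L$. By Lemma~\ref{holes}, those of
the form $(h_i(y),y)$ contain $x$ exactly $a(x)$ times in each position. By (c),
those of the form $(u,\mu_i(u))$ contain $x$ exactly $b(x)$ times in each position.
By (a), no pair has both forms. Hence each copy of $x$ has $q-a(x)-b(x)$ neighbours
in each of the other parts.
\end{proof}

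\begin{proposition}\label{criterion}
Given admissible permutations, every choice of triangle decompositions of the graphs
$G_L$, $L\in\mathcal{L}$, extends to a triangle presentation modulo $C=\F_q^*$ for
the planes $\Pi_i=\Pi(\Sigma_i)$. Distinct choices give distinct sets $\T$.
\end{proposition}

\begin{proof}
Define the bijections $\lambda_{i+1}\colon P_{i+1}\to L_{i-1}$ by
\[
x\mapsto x^\perp\quad(x\in P),\qquad 0\mapsto\ell_\infty,\qquad
\infty_U\mapsto\mu_i^{-1}(U^\perp)\quad(U\in\Sigma_{i+1}).
\]
By (b), the lines $\mu_i^{-1}(U^\perp)$ run once through $\Sigma_{i-1}$. Let $\T$
consist of the following triples $(x_0,x_1,x_2)$.
\begin{enumerate}[(T1)]
\item For each $i$ and each $U\in\Sigma_{i-1}$, the triple with
\[
x_{i-1}=\infty_U,\qquad x_i=\infty_{U'},\qquad x_{i+1}=0,
\]
where $U'=\lambda_{i-1}(\infty_U)$.
\item For each $i$ and each $x\in P$, the triple with
\[
x_{i-1}=x,\qquad x_i=\mu_i(x),\qquad x_{i+1}=\infty_U,
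\]
where $U\in\Sigma_{i+1}$ is determined by $\mu_i(x)\in U^\perp$.
\item The triple $(x,x,x)$, for each $x\in P$ such that $W_0(x)$ is not isotropic
and $\mu_0(x)\neq x$.
\item The triangles of the chosen decompositions of the graphs $G_L$.
\end{enumerate}
These triples have three, one, no and no fixed entries respectively, so
Definition~\ref{def}(2) holds. We check (1) against the list in
Lemma~\ref{quotient}.

The corners of a triple (T1) are $(\ell_\infty,\infty_U)$ in $\Pi_{i-1}$,
$(U',\infty_{U'})$ in $\Pi_i$ and $(\lambda_i(\infty_{U'}),0)$ in $\Pi_{i+1}$. As
$i$ and $U$ vary, they give every pair of kind (D) exactly once.

The corner of a triple (T2) in $\Pi_{i+1}$ is $(\mu_i(x)^\perp,\infty_U)$. Its
corner in $\Pi_{i-1}$ is $(\mu_i^{-1}(U^\perp),x)=(W_{i-1}(x),x)$. As $i$ and $x$
vary, they give every pair of kind (C) or (B) exactly once. The third corner is
$(x^\perp,\mu_i(x))$ in $\Pi_i$, and it is of kind (A) by (a).

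It remains to see that the corners of (T3) and (T4) in $\Pi_i$ give exactly once
each pair $(u^\perp,y)$ of kind (A) with $y\neq\mu_i(u)$, and nothing else.

Such a pair with $u=y$ exists precisely when $W_i(y)$ is not isotropic and
$\mu_i(y)\neq y$. The first condition does not depend on $i$. Neither does the
second, since by (a) the points moved by $\mu_i$ form the union of the sets $S_L$.
So these pairs are the corners of (T3).

Now let $u\neq y$ be orthogonal, and let $L$ be the isotropic line through them. If
$L\in\Sigma_i$, then $u\in L=W_i(y)^\perp$, so the pair is not of kind (A). If
$L\in\mathcal{L}$, the pair is of kind (A) precisely when $u\neq h_i(y)$. The
remaining pairs are therefore exactly the edges between copies $i-1$ and $i$ in the
graphs $G_L$. Each is a corner of exactly one triple (T4).

The decompositions can be read off from the triples of $\T$ that consist of three
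distinct points of $P$, which proves the last assertion.
\end{proof}

\section{The buildings and their lattices}

Let $\Sigma$ be a self-polar spread, and choose the alternating form so that
$\Sigma^\perp=\Sigma$. We first construct admissible permutations for three spreads
whose planes are all isomorphic to $\Pi(\Sigma)$. There are two cases.

\subsection{The general case}\label{general}

Assume that $q$ is odd, or that $\Sigma$ contains a non-isotropic line. Take
$\Sigma_0=\Sigma_1=\Sigma_2=\Sigma$. We need a permutation $\theta$ of $\Sigma$ with
\[
\theta^2=\mathrm{id}\qquad\text{and}\qquad\theta(U)\neq U^\perp
\quad\text{for all }U\in\Sigma.
\]
The polarity pairs off the non-isotropic lines of $\Sigma$, so the number of
isotropic ones has the parity of $q^2+1$. If $q$ is odd, let $\theta$ exchange the
isotropic lines in pairs and fix all other lines. If $q$ is even, do the same,
except that the isotropic line left over is exchanged with one non-isotropic line.

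The lines $U$ and $\theta(U)^\perp$ are distinct members of $\Sigma$, so they are
disjoint. Hence for $x\in U$ the plane $x^\perp$ does not contain $\theta(U)$, and
we can define
\[
\mu(x)=x^\perp\cap\theta(U)\in P.
\]
This is an involution of $P$ that maps $U$ onto $\theta(U)$. When $\theta(U)=U$, it
is the identity on $U$.

Put $\mu_0=\mu_1=\mu_2=\mu$. Condition (a) holds because
$W(\mu(x))^\perp=\theta(U)^\perp$ is disjoint from $U$. Condition (b) holds because
$\Sigma^\perp=\Sigma$. Condition (c) holds because $\mu$ is an involution. So these
permutations are admissible.

\subsection{Symplectic spreads in characteristic $2$}\label{symplectic}

We will use the following coordinates, valid in any characteristic. Write
$V=\F_q^2\oplus\F_q^2$, with the form
\[
\langle(a,b),(a',b')\rangle=\det(a,b')+\det(b,a').
\]
Put $W_\infty=0\oplus\F_q^2$, and $W_m=\{(a,ma)\mid a\in\F_q^2\}$ for a $2\times2$
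matrix $m$. Since $\det(ma,a')=\det(a,(\tr(m)I-m)a')$, we have
\begin{equation}\label{polar}
W_\infty^\perp=W_\infty,\qquad W_m^\perp=W_{m-\tr(m)I}.
\end{equation}

Now assume that $q\geq8$ is even and that all lines of $\Sigma$ are isotropic. No
permutation $\theta$ as above exists, so we put the spread in three different
positions. Taking two lines of $\Sigma$ as the two summands of $V$, with dual bases,
we may assume that $\Sigma=\{W_\infty\}\cup\{W_m\mid m\in M\}$. By \eqref{polar},
the matrices in $M$ have trace $0$.

Choose a matrix $e$ of trace $1$. Choose $\gamma_0,\gamma_1,\gamma_2\in\F_q$ with
$\gamma_i+\gamma_j\notin\{0,1\}$ for $i\neq j$, which is possible as $q\geq8$. Put
\[
\Sigma_i=\{W_\infty\}\cup\{W_{m+e+\gamma_iI}\mid m\in M\}.
\]
This is the image of $\Sigma$ under an invertible linear map, so
$\Pi(\Sigma_i)\cong\Pi(\Sigma)$. All the matrices $m+e+\gamma_iI$ have trace $1$.
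Hence $W_\infty$ is the only isotropic line of $\Sigma_i$.

For $\gamma\in\F_q$, let $t_\gamma(a,b)=(a,b+\gamma a)$, so that
$t_\gamma(W_m)=W_{m+\gamma I}$. For a point $x=\langle(a,b)\rangle$ outside
$W_\infty$, put $n(x)=\langle(0,a)\rangle$, and let $R(x)$ be the line through $x$
and $n(x)$. This line is isotropic, and its points other than $n(x)$ are the
$t_\gamma(x)$. Each line $W_m$ meets it in at most one point, and $n$ maps $W_m$
bijectively onto $W_\infty$.

Put $\delta_i=\gamma_{i-1}+\gamma_{i+1}+1$, and note that $\delta_i\notin\{0,1\}$.
By \eqref{polar}, $t_{\delta_i}$ maps the lines of $\Sigma_{i-1}$ onto the lines of
$\Sigma_{i+1}^\perp$. It fixes $W_\infty$ pointwise, which (a) does not allow, so we
modify it. Fix $m_0\in M$, let $U_i=W_{m_0+e+\gamma_{i-1}I}\in\Sigma_{i-1}$, and
define
\[
\begin{aligned}
\mu_i(x)&=t_{\delta_i}(x) &&\text{for }x\notin U_i\cup W_\infty,\\
\mu_i(x)&=n(x),\qquad \mu_i(n(x))=t_{\delta_i}(x) &&\text{for }x\in U_i.
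\end{aligned}
\]
This permutation of $P$ maps $U_i$ onto $W_\infty$ and $W_\infty$ onto
$t_{\delta_i}(U_i)$, so (b) holds.

Each point and its image are distinct points of one of the isotropic lines $R(x)$.
In particular they are orthogonal. To finish checking (a), let $y=\mu_i(x)$.
\begin{itemize}
\item If $y\in W_\infty$, then $W_i(y)^\perp=W_\infty$, which does not contain $x$.
\item If $x\in W_\infty$, then $W_i(y)^\perp$ has the form $W_m$, so it does not
contain $x$.
\item Otherwise $x=t_{\delta_i}(y)$. The line $W_i(y)^\perp=t_1(W_i(y))$ meets
$R(y)$ only in $t_1(y)$, and this point is not $x$ because $\delta_i\neq1$.
\end{itemize}

Finally, $S_L$ is empty unless $L$ is one of the lines $R(x)$. For such a line,
$S_L=L$ if $L$ meets $U_i$, and $S_L=L\setminus W_\infty$ otherwise. In both cases
$S_L$ is invariant under $\mu_i$. The lines $U_0,U_1,U_2$ are images of one another
under maps $t_\gamma$, which preserve $L$, so $S_L$ does not depend on $i$. This
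proves (c).

\subsection{Existence of the building}

We prove (1) and (2) in Theorem~\ref{main}. In view of
Propositions~\ref{building} and~\ref{criterion}, we only have to decompose each
graph $G_L$ into triangles. For large $q$, this follows from Lemma~\ref{divisible}
and Theorem~\ref{dense}.

Suppose that $q\geq7$ is odd, and use the permutations of \S\ref{general}. The three
maps $h_i$ are equal to a single map $h$. It is an involution, because
$W(h(y))=W(y)^\perp$. It moves only points on non-isotropic lines of $\Sigma$,
whereas $\mu$ moves only points on isotropic lines of $\Sigma$. The pairs
$\{y,h(y)\}$ with $h(y)\neq y$ and the pairs $\{x,\mu(x)\}$ with $x\in S_L$ are
therefore disjoint. Together with the remaining single points, they partition $L$.
The graph $G_L$ is exactly the graph that Theorem~\ref{holey} associates with this
partition, and $|L|=q+1$ is even and at least~$8$. \qed

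\subsection{The number of buildings}

We prove (3) in Theorem~\ref{main}. Let $q$ be large. Fix the spreads and the
admissible permutations, and hence the maps $\lambda_i$.

\begin{lemma}\label{many}
Proposition~\ref{criterion} gives at least $\exp(c_1q^5\log q)$ distinct sets $\T$,
where $c_1>0$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $L\in\mathcal{L}$ and $k=\lfloor q/100\rfloor$. Join two distinct points of $L$
when one is the image of the other under some $h_i$ or $\mu_i$. This graph has
maximum degree at most $12$, so it has an independent set of size at least
$(q+1)/13\geq3k$. Choose disjoint subsets $K_0,K_1,K_2$ of that set, each of size
$k$, and view $K_i$ inside copy $i$ of $L$. They span a complete tripartite subgraph
of $G_L$.

Deleting the edges of this subgraph leaves a divisible graph in which each vertex
has at least $q-2-k\geq0.97(q+1)$ neighbours in each of the other parts. By
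Theorem~\ref{dense}, every Latin square on $K_0,K_1,K_2$ thus extends to a triangle
decomposition of $G_L$. There are at least $k!\,(k-1)!\cdots1!$ Latin squares of
order $k$, and the logarithm of this number has order $q^2\log q$. The choices for
different lines are independent, and
$|\mathcal{L}|\geq(q+1)(q^2+1)-(q^2+1)>q^3$.
\end{proof}

\begin{lemma}\label{few}
A given building is isomorphic to $\Delta_\T$ for at most
$\exp(O(q^4\log^2q))$ of these sets $\T$.
\end{lemma}

\begin{proof}
Let $N=q^4+q^2+1$ be the number of points of $\Pi$. A plane with a proper subplane
of order $r$ has order at least $r^2$. So $\Pi$ is generated by $O(\log q)$ points,
and its incidence graph has at most $A=\exp(O(\log^2q))$ automorphisms.

Let $\Delta$ be isomorphic to one of our buildings. Then $\Aut(\Delta)$ has at most
three orbits of vertices, and we fix a representative of each. Suppose that
$\Delta_\T\cong\Delta$. Identify the two buildings so that some vertex $w$ lying
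over $v_0\in Y$ is one of the representatives.

The projection $\Delta\to Y$ labels each edge by an element of
$P_0\sqcup P_1\sqcup P_2$. At any vertex, the labels of the edges are determined by
an index $i$ and an isomorphism from the link to the incidence graph of $\Pi_i$.
There are at most $3A$ possibilities for these data. Every triangle of $Y$ lifts to
a triangle containing $w$. Hence $\T$ is determined by $w$ and by the data at $w$
and at its $2N$ neighbours. This leaves at most
$3(3A)^{2N+1}=\exp(O(q^4\log^2q))$ possibilities.
\end{proof}

Dividing the bound of Lemma~\ref{many} by that of Lemma~\ref{few} gives (3), with
$c=c_1/2$ and $q_0$ large enough. This completes the proof of Theorem~\ref{main}.

\subsection{Examples of self-polar spreads}

We prove Corollary~\ref{families} by checking that each of the spreads is
self-polar.

\begin{enumerate}[(i)]
\item A subregular spread is obtained from a regular spread by replacing some
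pairwise disjoint reguli with their opposite reguli. A single replacement gives the
Hall plane. The regular spread consists of the one-dimensional
$\F_{q^2}$-subspaces of $\F_{q^2}^2$, and these are isotropic for the form
$\mathrm{Tr}_{\F_{q^2}/\F_q}\circ\det$. If a line meets every member of a regulus of
isotropic lines, then so does its polar line. The polarity therefore preserves each
of the opposite reguli.

\item By \cite{GJ}, the spread of a conical flock consists of $W_\infty$ and the
lines $W_m$ with
\[
m=\begin{pmatrix}u+g(t)&f(t)\\ t&u\end{pmatrix},\qquad t,u\in\F_q,
\]
for suitable functions $f$ and $g$. This set of matrices is closed under adding
scalar matrices, so the spread is self-polar by \eqref{polar}.

\item A symplectic spread consists of isotropic lines by definition. For the
L\"uneburg spreads, see \cite{Luneburg}.

\item A lifted spread \cite{HMO} consists of $W_\infty$ and the lines $W_m$ with
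\[
m=\begin{pmatrix}u&f(t)\\ t&u^r\end{pmatrix},\qquad t,u\in\F_{r^2},
\]
where $f$ is computed from the given spread of $\PG(3,r)$. Passing from $m$ to
$m-\tr(m)I$ replaces $u$ by $-u^r$. So \eqref{polar} applies again. \qed
\end{enumerate}

\subsection{Limits of the construction}\label{limits}

Self-polarity is used only to find admissible permutations.
Proposition~\ref{criterion} applies to any three spreads for which they exist, but
we have not been able to treat an arbitrary spread of $\PG(3,q)$. The method also
needs dimension two over the kernel, since that is what makes the quotient in
Lemma~\ref{quotient} almost independent of the plane. Finally, our lattices have
torsion and three orbits of vertices. They answer Kantor's problem as formulated in
\cite{Radu}, but they do not give new answers to Howie's question
\cite[Question~6.12]{Howie}, which asks for a simply transitive action.

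\end{document}
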